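\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{question*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\edim}{edim}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\x}{\boldsymbol x}
\newcommand{\T}{\mathcal T}

\title[Growth of the dualizing module]{On the growth of the dualizing
module of a local ring or a finite complex}
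\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform gap theorem for the growth of dualizing modules.  If a
simply connected finite complex fails Poincar\'e duality over a field, then
its Spivak fibre has exponentially growing homology, at a rate bounded
below in terms of the dimension alone.  The same bound holds for the
canonical module of a non-Gorenstein local ring, in terms of the
codimension.  The method also shows that, over every field, the loop space
homology of a simply connected finite complex grows either polynomially or
exponentially.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\m,k)$ be a Noetherian local ring, and index its Bass numbers so
that they start in degree zero:
\[
\mu_n(R)=\dim_k\Ext_R^{n+\depth R}(k,R).
\]
The ring is Gorenstein precisely when this sequence is $1,0,0,\dots$.  When
$R$ is Cohen--Macaulay with canonical module $\omega$, the $\mu_n(R)$ are
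the Betti numbers $b_n(\omega)$.  Following Huneke, Jorgensen and Leuschke
\cite{JL} asked whether these must grow exponentially when $R$ is not
Gorenstein.  Behind this lay the question of how near a ring can come to
being Gorenstein, if nearness is measured by growth.  They proved
exponential growth for several classes of rings.  Further classes are
treated by Christensen, Striuli and Veliche \cite{CSV} and by Avramov
\cite{Av12}, and Kimura \cite{Ki} handles many graded rings by means of the
roots of the Hilbert series.

In the dictionary between local algebra and homotopy theory \cite{AH}, the
counterpart of $R$ is the cochain algebra of a simply connected space $X$
with $H_*(X;k)$ finite dimensional, where $k$ is a field.  Let $c$ be the
top degree of $H_*(X;k)$, let $A=C_*(\Omega X;k)$, and put
\[
\mu_n(X)=\dim_k H_{n-c}\bigl(\RHom_A(k,A)\bigr).
\]
F\'elix, Halperin and Thomas \cite{FHT88} show that these are the Bass
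numbers of the cochain algebra, and that they sum to $1$ if and only if
$H^*(X;k)$ satisfies Poincar\'e duality.  For a finite complex they are, up
to a shift, the reduced Betti numbers of the Spivak fibre.  In positive
characteristic the cochain algebra is commutative only up to homotopy, so
the methods of commutative algebra do not transfer directly.  We consider
the following form of the problem, for rings and spaces at once.

\begin{question*}
If duality fails, must the numbers $\mu_n$ grow exponentially, at a rate
that depends only on the codepth of the ring or the dimension of the space?
\end{question*}

The answer is yes.  For $c\ge0$ set
\[
\gamma_c=1+\frac{e^{-5\sqrt{c+1}}}{8(c+1)^2}.
\]

\begin{thmA}
Let $\mu_n$ and $c$ be given by one of the following.
\begin{enumerate}
\item $\mu_n=\mu_n(X)$, where $X$ is simply connected, $H_*(X;k)$ is finite
dimensional with top degree $c$, and $H^*(X;k)$ does not satisfy Poincar\'e
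duality.
\item $\mu_n=\mu_n(R)$, where $R$ is a non-Gorenstein local ring and
$c=\edim R-\depth R$.
\end{enumerate}
Then $\mu_n+\mu_{n+1}+\dots+\mu_{n+c}\ge\gamma_c^{\,n}$ for all $n\gg0$.
If $R$ is moreover Cohen--Macaulay, then $\mu_n(R)\ge\gamma_c^{\,n}$ for
all $n\gg0$.
\end{thmA}

For rings, the point of the theorem is that the rate is uniform.

The model for the question in \cite{JL} was the behavior of the residue
field, whose Betti numbers grow either polynomially or exponentially
\cite{Av84}.  For spaces the corresponding numbers are the
$\dim_kH_n(\Omega X;k)$, and the same dichotomy holds in characteristic
zero \cite{FHT82}.  Whether it holds in characteristic $p$ is a question of
long standing.  The best general result known to us, due to F\'elix,
Halperin and Thomas \cite{FHT93}, is that growth which is not polynomial is
at least $K^{\sqrt n}$ for some $K>1$.  The inequality behind Theorem~A
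settles this question, and does so for all homotopy fibres.

\begin{thmB}
Let $k$ be any field.  Let $E\to X$ be a map with homotopy fibre $F$, where
$X$ is simply connected and $H_*(E;k)$ and $H_*(X;k)$ are finite
dimensional.  Let $c$ be the top degree of $H_*(X;k)$, and put
$b_n=\dim_kH_n(F;k)$.  Then one of the following holds.
\begin{enumerate}
\item There is a constant $C$ with $b_0+\dots+b_n\le Cn^c$ for all $n\ge1$.
\item There are $1<\alpha<\beta$ with
$\alpha^n\le b_n+\dots+b_{n+c}\le\beta^n$ for all $n\gg0$.
\end{enumerate}
In particular this applies to $F=\Omega X$.
\end{thmB}

Section~1 isolates what the two settings share, and introduces a function
$\eps(t)$ measuring how nearly exact a finite object can be when degree $n$
is given weight $t^n$.  The main step
(Proposition~\ref{prop:interp}) shows that $\eps$ obeys a version of the
Lagrange interpolation formula for polynomials of degree $c$.  Duality
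relates $\eps(t)$ to $\eps(1/t)$, and Theorem~A follows.  Three ingredients
have older sources.  The vanishing of long composites of ghost maps goes
back to Kelly \cite{Ke}, the function $\eps$ was suggested by weighted
$L^2$-Betti numbers \cite{DDJO}, and the interpolation nodes are those of
Newma \cite{Ne}.

In Section~2 we prove Theorem~B, apply it to classifying spaces of finite
groups, and deduce criteria for Poincar\'e duality and for the Gorenstein
property.  Section~3 contains examples.  For spaces the rate in Theorem~A
must depend on $c$; we have not been able to decide whether this is so for
rings.  Nor do we settle the second question of \cite{JL}, whether
$b_1(\omega)\le b_0(\omega)$ forces a ring to be Gorenstein.

Throughout, spaces have the homotopy type of CW complexes and homology has
coefficients in $k$.  Rings are commutative and Noetherian unless otherwise
stated, and $\lambda$ denotes length.

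\section{Exponential growth}

We begin by listing the formal properties that the argument uses.

Let $(\T,\otimes,\one)$ be a tensor triangulated category with two
homological functors $V$ and $H$ to graded $k$-vector spaces, finite
dimensional in each degree.  For $Z\in\T$ write
\[
b_n(Z)=\dim V_n(Z),\qquad h_n(Z)=\dim H_n(Z),
\]
\[
P_Z(t)=\sum_nb_n(Z)t^n,\qquad h_Z(t)=\sum_nh_n(Z)t^n.
\]
For $t>0$ these series take values in $[0,\infty]$.  Call $Z$ \emph{finite}
if $V(Z)$ has finite total dimension, and call a morphism $f$ a
\emph{ghost} if $V(f)=0$.

\begin{defn}\label{def:local}
We call $\T$ a \emph{local category of width $c$} and sign
$\sigma\in\{1,-1\}$ if the following conditions hold.
\begin{enumerate}
\item[(L1)] For each $Z$, one has $b_n(Z)=0$ for $n\ll0$.  Also
$V(\one)=k$, and $V(Z\otimes Z')\cong V(Z)\otimes_kV(Z')$ naturally.  If
$V(Z)$ is concentrated in degree $n$, then $Z$ is a direct sum of $b_n(Z)$
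copies of $\Sigma^n\one$.
\item[(L2)] For each $Z$ and $n$ there is an exact triangle
\begin{align*}
&Z_{<n}\to Z\to Z_{\ge n}\to\Sigma Z_{<n}&&\text{if }\sigma=1,\\
&Z_{\ge n}\to Z\to Z_{<n}\to\Sigma Z_{\ge n}&&\text{if }\sigma=-1,
\end{align*}
whose last map is a ghost, with $V(Z_{<n})$ and $V(Z_{\ge n})$ concentrated
in the indicated degrees.
\item[(L3)] One has $h_i(\one)=0$ for $i>c$, and $h_c(\one)\ne0$.  If
$b_i(Z)=0$ for all $i<n$, then $h_i(Z)=0$ for all $i<n$ and
$h_n(Z)=b_n(Z)$.
\item[(L4)] The functor $H$ kills every composite of $c+1$ ghosts.
\item[(L5)] There are an object $D$ and an involution $Z\mapsto Z^*$ on
isomorphism classes of finite objects such that
\[
b_n(Z^*)=b_{-n}(Z)\qquad\text{and}\qquad h_n(D\otimes Z)=h_{c-n}(Z^*).
\]
\end{enumerate}
We call $D$ the \emph{dualizing object}.
\end{defn}

Taking $Z=\one$ in (L5) shows that $H(D)$ lies in degrees $0,\dots,c$, with
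$h_0(D)\neq0$.  By (L3), then, $V(D)$ begins in degree $0$.

\begin{prop}\label{prop:examples}
Each complete local ring $R$ gives a local category of width
$\edim R-\depth R$ in which $b_n(D)=\mu_n(R)$.  Each simply connected space
$X$ with finite dimensional homology of top degree $c$ gives a local
category of width $c$ in which $b_n(D)=\mu_n(X)$.
\end{prop}

\begin{proof}
\emph{Rings.}  Let $\T$ be the derived category of complexes whose homology
is bounded below and degreewise finitely generated, with the derived tensor
product.  Let $K$ be the Koszul complex on a minimal generating set of
$\m$, and put
\[
V(Z)=H_*(Z\otimes^{\mathbf L}_Rk),\qquad H(Z)=H_*(Z\otimes_RK).
\]
Minimal free resolutions give (L1), and their brutal truncations give (L2)
with $\sigma=1$.  Depth sensitivity of $K$ and right exactness of the
tensor product give (L3).

The modules $H_i(K)$ are $k$-vector spaces and vanish unless $0\le i\le c$.
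The soft truncations of $K$ therefore induce a natural filtration of $H(Z)$
with $c+1$ layers, each a natural subquotient of a shift of some
$V(Z)\otimes_kH_i(K)$.  A ghost acts as zero on each layer, which proves
(L4).

Put $e=\edim R$ and $d=\depth R$.  Let $D$ be the dualizing complex whose
homology begins in degree $0$, so that $b_n(D)=\mu_n(R)$, and let
$Z^*=\RHom_R(Z,R)$.  For finite, that is, perfect, $Z$ we have
\[
\RHom_R(Z^*\otimes K,\Sigma^dD)\simeq\Sigma^{d-e}(D\otimes Z\otimes K).
\]
On complexes with finite length homology, $\RHom_R(-,\Sigma^dD)$ is Matlis
duality.  This gives (L5).

\emph{Spaces.}  Consider local systems of chain complexes of $k$-vector
spaces on $X$, in the homotopy coherent sense, with the fibrewise tensor
product.  Equivalently, these are DG modules over $A=C_*(\Omega X)$; the
unit corresponds to $k$.  Let $V(Z)$ be the homology of the fibre, let
\[
H(Z)=H_*(X;Z)=\Tor^A(k,Z),
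\]
and let $\T$ consist of those $Z$ for which $V(Z)$ is bounded below and
degreewise finite dimensional.

Since $\pi_1(X)=1$, a local system of vector spaces is constant.  This and
the K\"unneth formula give (L1).  Fibrewise Postnikov truncation gives (L2)
with $\sigma=-1$.  The Serre spectral sequence
\[
E^2_{ij}=H_i(X)\otimes_kV_j(Z)\Longrightarrow H_{i+j}(Z)
\]
shows that $H(Z)$ is degreewise finite dimensional and satisfies (L3).  It
is natural and has only $c+1$ columns, so (L4) follows as before.

The DG algebra $A$ has $H_0(A)=k$, and $\Tor^A(k,k)=H_*(X)$ is finite
dimensional.  So $k$ has a finite semifree resolution over $A$, and
\[
\RHom_A(k,Z)\simeq\RHom_A(k,A)\otimes^{\mathbf L}_AZ.
\]
Regard the right $A$-module $D=\Sigma^c\RHom_A(k,A)$ as a local system.  It
lies in $\T$, and the displayed formula reads
$H^{c-n}(X;Z)\cong H_n(X;D\otimes Z)$; compare \cite{Kl} and
\cite[Theorem~I.4.1]{NS}.  For finite $Z$ let $Z^*$ be the fibrewise dual.
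Then $H^{c-n}(X;Z)$ is dual to $H_{c-n}(X;Z^*)$, which proves (L5).
\end{proof}

For the rest of this section, fix a local category of width $c$ and sign
$\sigma$, and let $a$ be the total dimension of $H(\one)$.  By (L1) and
(L2), a finite object $W$ is an iterated extension of objects
$\Sigma^i\one$, each occurring $b_i(W)$ times.  Hence
\begin{equation}\label{eq:cells}
h_m(Z\otimes W)\le\sum_ih_{m-i}(Z)\,b_i(W)
\end{equation}
for all $Z$.  Taking $Z=\one$, we see that if $V(W)$ vanishes above degree
$n$, then $H(W)$ vanishes above degree $n+c$.

\begin{defn}
For $M\in\T$ and $t>0$, put
\[
\eps_M(t)=\inf_Z\frac{h_{M\otimes Z}(t)}{P_Z(t)},
\]
where $Z$ runs over the nonzero finite objects.  We write $\eps$ for
$\eps_\one$.
\end{defn}

Choosing $Z=\one$ gives $\eps_M(t)\le h_M(t)$.  By (L5) we have
$h_{D\otimes Z}(t)=t^ch_{Z^*}(1/t)$ and $P_Z(t)=P_{Z^*}(1/t)$, so
\begin{equation}\label{eq:dual}
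\eps_D(t)=t^c\,\eps(1/t).
\end{equation}

Our main tool says that $\eps$ cannot be small at $c+1$ separated points,
and that its values at such points control its values further to the right.

\begin{prop}\label{prop:interp}
Let $0<t_0<\dots<t_c<1$, and set
\[
q_j=\frac{\eps(t_j)}{\prod_{i\ne j}|t_i-t_j|}\qquad(0\le j\le c).
\]
Then
\begin{enumerate}
\item $t_0^c\le\sum_jq_j$, and
\item $t_0^c\,\eps(s)\le\sum_jq_j\prod_{i\ne j}(s-t_i)$ for every $s>t_c$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_0,\dots,Z_c$ be nonzero finite objects.  We truncate each of them,
tensor the truncations together, and average over the places where the cuts
are made.

For $\bn=(n_0,\dots,n_c)\in\mathbb Z^{c+1}$ write $|\bn|=\sum n_i$ and
$\bt^{\bn}=\prod t_i^{n_i}$.  Define
\begin{align*}
E_j(\bn)&=\bigotimes_{i<j}\Sigma^\sigma(Z_i)_{<n_i}\otimes
\bigotimes_{i\ge j}(Z_i)_{\ge n_i}&&(0\le j\le c+1),\\
C_j(\bn)&=\bigotimes_{i<j}\Sigma^\sigma(Z_i)_{<n_i}\otimes Z_j\otimes
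\bigotimes_{i>j}(Z_i)_{\ge n_i}&&(0\le j\le c).
\end{align*}
Let $W(\bn)=\bigotimes_i(Z_i)_{<n_i}$, so that
$E_{c+1}=\Sigma^{\sigma(c+1)}W$.  By (L2) there are exact triangles
\begin{align*}
&C_j\to E_j\to E_{j+1}\to\Sigma C_j&&\text{if }\sigma=1,\\
&E_{j+1}\to E_j\to C_j\to\Sigma E_{j+1}&&\text{if }\sigma=-1.
\end{align*}
By (L1), the map between $E_j$ and $E_{j+1}$ is a ghost.  By (L4), the
composite of all $c+1$ of these maps is killed by $H$.

If a composite of linear maps is zero, then the dimension of its source is
at most the sum of the dimensions of the kernels, and the dimension of its
target is at most the sum of the dimensions of the cokernels.  For either
sign, the long exact sequences therefore yield
\begin{equation}\label{eq:corners}
h_m(E_0)\le\sum_jh_m(C_j)\qquad\text{and}\qquad
h_m(W)\le\sum_jh_{m+\sigma c}(C_j).
\end{equation}

Next, for $r\in\mathbb Z$, we estimate
\[
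S_j(r)=\sum_{\bn}\bt^{\bn}\,h_{|\bn|+r}\bigl(C_j(\bn)\bigr).
\]
All terms below are nonnegative, so sums may be rearranged freely.  By
\eqref{eq:cells}, the number $h_{|\bn|+r}(C_j(\bn))$ is at most the sum of
the products $h_u(Z_j)\prod_{i\ne j}b_{m_i}(Z_i)$ over the integers $u$ and
$m_i$ satisfying $m_i<n_i$ for $i<j$, $m_i\ge n_i$ for $i>j$, and
\[
n_j=u+\sigma j-r+\sum_{i\ne j}(m_i-n_i).
\]
Use this equation to eliminate $n_j$.  After multiplication by $\bt^{\bn}$,
the product becomes
\[
t_j^{\sigma j-r}\;h_u(Z_j)t_j^u\;
\prod_{i\ne j}b_{m_i}(Z_i)\,t_i^{m_i}\,(t_j/t_i)^{m_i-n_i}.
\]
Now sum over $m_i-n_i$, which is negative for $i<j$ and nonnegative for
$i>j$.  Because the nodes increase, each geometric series converges, with
sum $t_i/|t_i-t_j|$.  Put $\Pi=\prod_iP_{Z_i}(t_i)$ and
$\eta_j=h_{Z_j}(t_j)/P_{Z_j}(t_j)$.  We have shown that
\begin{equation}\label{eq:S}
S_j(r)\le\Pi\;t_j^{\sigma j-r}\,\eta_j\prod_{i\ne j}\frac{t_i}{|t_i-t_j|}.
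\end{equation}

(1).  By (L3) we have $h_{|\bn|}(E_0(\bn))=\prod_ib_{n_i}(Z_i)$.  Multiply
by $\bt^{\bn}$, sum over $\bn$, and apply \eqref{eq:corners} to get
$\Pi\le\sum_jS_j(0)$.  Since $t_j^{\sigma j}\le t_0^{-c}$ and $t_i<1$, the
estimate \eqref{eq:S} gives (1) with $\eta_j$ in place of $\eps(t_j)$.  The
objects $Z_j$ may be chosen independently, so we may pass to the infimum in
each.

(2).  The object $W(\bn)$ is finite, so
$\eps(s)P_{W(\bn)}(s)\le h_{W(\bn)}(s)$.  Multiply this by
$\bt^{\bn}s^{-|\bn|}$ and sum over $\bn$.  The left side becomes
\[
\eps(s)\prod_i\ \sum_{m_i<n_i}b_{m_i}(Z_i)\,t_i^{m_i}(t_i/s)^{n_i-m_i}
=\eps(s)\,\Pi\prod_i\frac{t_i}{s-t_i}.
\]
Since $V(W(\bn))$ vanishes above degree $|\bn|-c-1$, the homology
$H(W(\bn))$ vanishes above degree $|\bn|-1$.  By \eqref{eq:corners} and
\eqref{eq:S}, the right side is thus at most
\[
\sum_{r\le-1}s^r\sum_jS_j(r+\sigma c)\le
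\Pi\sum_jt_j^{\sigma(j-c)}\,\eta_j\,\frac{t_j}{s-t_j}
\prod_{i\ne j}\frac{t_i}{|t_i-t_j|}.
\]
Comparing the two sides, we find
\[
\eps(s)\le\sum_jt_j^{\sigma(j-c)}\,\eta_j
\prod_{i\ne j}\frac{s-t_i}{|t_i-t_j|}.
\]
As $t_j^{\sigma(j-c)}\le t_0^{-c}$, passing to the infimum proves (2).
\end{proof}

The next lemma converts information about $\eps$ into growth.  Write
\[
w_n(M)=b_{n-c-1}(M)+\dots+b_{n-1}(M).
\]

\begin{lemma}\label{lem:growth}
Let $M$ be an object for which $H(M)$ has finite total dimension.
\begin{enumerate}
\item One has $b_n(M)\le a\,w_n(M)$ for $n\gg0$.  In particular, $b_n(M)$
grows at most exponentially.
\item Suppose that $0<t<1$, that $\eps(t)>0$, and that
$\eps(t)P_M(t)>\eps_M(t)$; here $P_M(t)=\infty$ is allowed.  Then there is
a constant $\kappa>0$ such that $w_n(M)\ge\kappa\,t^{-n}$ for all $n\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ exceed the top degree of $H(M)$.  For $m<n$ we have
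$h_m(M_{\ge n})=0$ by (L3).  For $m\ge n$, the triangle in (L2) gives
$h_m(M_{\ge n})\le h_{m-\sigma}(M_{<n})$.  By \eqref{eq:cells}, therefore,
\begin{equation}\label{eq:tail}
\sum_mh_m(M_{\ge n})\le\sum_{m\ge n-1}h_m(M_{<n})\le a\,w_n(M).
\end{equation}
Since $b_n(M)=h_n(M_{\ge n})$, this proves (1).

For (2), tensor the same triangle with a nonzero finite object $Z$.  As
$M_{<n}\otimes Z$ is finite, we obtain
\begin{align*}
\eps(t)P_{M_{<n}}(t)P_Z(t)&\le h_{M_{<n}\otimes Z}(t)\\
&\le h_{M\otimes Z}(t)+t^{-1}h_{M_{\ge n}\otimes Z}(t)\\
&\le h_{M\otimes Z}(t)+a\,w_n(M)\,t^{n-1}P_Z(t),
\end{align*}
using \eqref{eq:cells} and \eqref{eq:tail} in the last step.  Dividing by
$P_Z(t)$ and taking the infimum over $Z$ gives
\[
\eps(t)P_{M_{<n}}(t)-\eps_M(t)\le a\,w_n(M)\,t^{n-1}.
\]
The left side is nondecreasing in $n$, and by hypothesis it is eventually
positive.
\end{proof}

To apply this to $D$, we need a first, crude, lower bound for $P_D$.

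\begin{lemma}\label{lem:gaps}
If $\dim V(D)\ne1$, then $P_D(t)\ge\dfrac1{(c+1)(1-t)}$ for $0<t<1$.
\end{lemma}

\begin{proof}
We first show that $D$ is not finite.  Suppose that it is.  Then
$D\otimes Z$ is finite whenever $Z$ is, so
\[
\eps(t)P_D(t)\le\eps_D(t)=t^c\eps(1/t)\qquad\text{for all }t>0.
\]
By Proposition~\ref{prop:interp}(1) there is a $t$ with $\eps(t)>0$, and
then $\eps(1/t)>0$ as well.  Multiplying the inequalities for $t$ and $1/t$
gives $P_D(t)P_D(1/t)\le1$.  By the Cauchy--Schwarz inequality,
$P_D(1)\le1$.  Since $V(D)\ne0$, this contradicts the hypothesis.

Thus the degrees in which $V(D)$ is nonzero form an infinite sequence
beginning with $0$.  Let $m<n$ be consecutive terms, and suppose that
$n>m+c+1$.  Then $H(D_{<n})$ vanishes above degree $m+c$, hence in degrees
$\ge n-1$.  So (L2) and (L3) give $h_n(D)=h_n(D_{\ge n})=b_n(D)\ne0$, which
is impossible as $n>c$.  Consecutive terms therefore differ by at most
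$c+1$, and
\[
P_D(t)\ge\frac1{1-t^{c+1}}\ge\frac1{(c+1)(1-t)}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:gap}
In a local category of width $c$, either $\dim V(D)=1$, or there is a
$\gamma>\gamma_c$ such that $w_n(D)\ge\gamma^n$ for all $n\gg0$.
\end{thm}

\begin{proof}
Assume that $\dim V(D)\neq1$.  We look for a point $t$, close to $1$, at
which $\eps(1/t)$ is not much larger than $\eps(t)$.  Put
\[
m=c+1,\qquad\delta=\frac2{\sqrt m},\qquad N=e^{\pi^2/(2\delta)},
\]
and for $0\le j\le c$ let
\[
u_j=\frac{e^{-j\delta}}{16m^2N},\qquad t_j=\frac{1-u_j}{1+u_j}.
\]
Then $0<t_0<\dots<t_c<1$.  Moreover $1-t_0\le2u_0$, so that
$t_0^c\ge1-2cu_0\ge\frac12$.

In the notation of Proposition~\ref{prop:interp}, choose $l$ with $q_l$
maximal, and write $t=t_l$ and $s=1/t$.  By part (1) of that proposition,
$\eps(t)>0$.  For every $j$ we have
\[
\frac{s-t}{s-t_j}\le\frac{s-t}{s-1}=1+t\le2.
\]
So each of the $m$ terms on the right side of part (2) is at most twice the
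term with $j=l$.  Together with \eqref{eq:dual}, this gives
\[
\eps_D(t)=t^c\eps(s)\le4m\,t^cq_l\prod_{i\ne l}(s-t_i)
=4m\,\eps(t)\prod_{i\ne l}\frac{1-t_it_l}{|t_i-t_l|}.
\]
By the choice of nodes,
\[
\frac{1-t_it_l}{|t_i-t_l|}=\frac{u_i+u_l}{|u_i-u_l|}
=\coth\frac{|i-l|\delta}2.
\]
The logarithm of the product of these numbers is at most
\[
2\sum_{j\ge1}\log\coth\frac{j\delta}2
\le\frac2\delta\int_0^\infty\log\coth\frac x2\,dx=\frac{\pi^2}{2\delta}.
\]
We conclude that $\eps_D(t)\le4mN\eps(t)$.

On the other hand, $1-t\le2u_0$, so Lemma~\ref{lem:gaps} gives
$P_D(t)\ge1/(2mu_0)=8mN$.  Lemma~\ref{lem:growth}(2) now applies, and
$w_n(D)\ge\kappa t^{-n}$ for $n\gg0$.  Finally,
\[
t^{-1}\ge t_c^{-1}>1+2u_c
\ge1+\frac{e^{-(2+\pi^2/4)\sqrt m}}{8m^2}>\gamma_c,
\]
so any $\gamma$ strictly between $\gamma_c$ and $t^{-1}$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Completion changes neither the Bass numbers nor the codepth of a ring.  In
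both cases the hypothesis says that $\sum_n\mu_n\ne1$, so the first
assertion follows from Proposition~\ref{prop:examples} and
Theorem~\ref{thm:gap}.

If $R$ is Cohen--Macaulay, then the $\mu_n(R)$ are the Betti numbers of the
canonical module of an Artinian reduction $\overline R$.  Hence
$\mu_{n+1}\le\lambda(\overline R)\mu_n$ for all $n\ge 0$, and
$\mu_n+\dots+\mu_{n+c}$ is at most a constant multiple of $\mu_n$.  The
constant is absorbed by the strict inequality $\gamma>\gamma_c$.
\end{proof}

\section{Growth of homotopy fibres; criteria for duality}

Theorem~\ref{thm:gap} used both halves of Proposition~\ref{prop:interp}.
The first half alone rules out intermediate growth, for any object with
finite dimensional homology.

\begin{thm}\label{thm:dichotomy}
Let $M$ be an object of a local category of width $c$, and suppose that
$H(M)$ has finite total dimension.  Then either
$\sum_{i\le n}b_i(M)=O(n^c)$, or there are $1<\alpha<\beta$ such that
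$\alpha^n\le w_n(M)\le\beta^n$ for all $n\gg0$.
\end{thm}

\begin{proof}
Suppose that the second alternative fails.  Let $B$ be the maximum of the
Laurent polynomial $h_M$ on $[\frac12,1]$.  By Lemma~\ref{lem:growth},
\[
\eps(t)P_M(t)\le\eps_M(t)\le B
\]
for every $t\in[\frac12,1)$ with $\eps(t)>0$.

Given $n\ge2(c+1)$, apply Proposition~\ref{prop:interp}(1) to the nodes
$t_j=1-(c+1-j)/n$.  These lie in $[\frac12,1)$ and are at least $1/n$
apart.  One of them, say $t$, therefore satisfies
\[
\eps(t)\ge\frac1{2^c(c+1)n^c}.
\]
Since $(1-x)^{-1/x}\le4$ for $0<x\le\frac12$, we also have
$t^{-n}\le4^{c+1}$.  Hence
\[
\sum_{i\le n}b_i(M)\le t^{-n}P_M(t)\le4^{c+1}\,2^c(c+1)B\,n^c.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $M$ be the local system on $X$ formed by the chains on the homotopy
fibres of $E\to X$.  Then $V(M)=H_*(F)$ and $H(M)=H_*(E)$.  By the Serre
spectral sequence, $H_*(F)$ is degreewise finite dimensional.  So $M$
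belongs to the local category of $X$, and Theorem~\ref{thm:dichotomy}
applies.  For the last statement take $E$ to be a point.
\end{proof}

Levi \cite{Le} showed that the loop space homology of the $p$-completed
classifying space of a finite group has either polynomial or at least
semi-exponential growth.  We can remove the prefix.

\begin{cor}
Let $G$ be a finite group and $p$ a prime.  Then the sums
$\sum_{i\le n}\dim H_i(\Omega(BG^\wedge_p);\mathbb F_p)$ either are bounded
by a polynomial in $n$ or grow exponentially.
\end{cor}

\begin{proof}
We use standard properties of $p$-completion \cite{BK}.  The space
$BG^\wedge_p$ has finite fundamental group $G/O^p(G)$ and universal cover
$BO^p(G)^\wedge_p$, so we may assume that $G=O^p(G)$.  Embed $G$ in some
$SU(m)$.  Then $X=(SU(m)/G)^\wedge_p$ is simply connected, with finite
dimensional mod $p$ homology.  As $BSU(m)$ is simply connected, completion
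preserves the fibration $SU(m)/G\to BG\to BSU(m)$.  Extending it to the
left exhibits $\Omega(BG^\wedge_p)$ as the homotopy fibre of a map
$SU(m)^\wedge_p\to X$.  Now apply Theorem~B.
\end{proof}

We turn to criteria for duality.  Because the rate in Theorem~A is uniform,
it suffices to have an exponential upper bound with a small enough base.

\begin{cor}
Let $X$ be simply connected, with finite dimensional homology of top degree
$c$.  If
\[
\limsup_{n\to\infty}\bigl(\dim_kH_n(\Omega X)\bigr)^{1/n}<\gamma_c,
\]
then $H^*(X)$ satisfies Poincar\'e duality.
\end{cor}

\begin{proof}
The minimal semifree resolution of $k$ over $C_*(\Omega X)$ has a basis
indexed by a basis of $H_*(X)$.  Hence
\[
\mu_n(X)\le\sum_{i=0}^c\dim_kH_i(X)\cdot\dim_kH_{n-c+i}(\Omega X).
\]
Under the hypothesis, this is incompatible with the conclusion of
Theorem~A.
\end{proof}

For rings we obtain a criterion of the kind introduced by Ulrich \cite{Ul}.
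It is proved in \cite[Section~2]{JL} for a restricted class of rings, under
the stronger hypothesis $\lambda(\m M/\x M)\le\lambda(M/\m M)$.  The
estimate on Betti numbers in the proof is taken from there.

\begin{cor}
Let $R$ be a Cohen--Macaulay local ring of embedding codimension $c$.  Let
$M$ be a nonzero Cohen--Macaulay $R$-module and $\x$ a maximal $M$-regular
sequence, and suppose that
\begin{enumerate}
\item $\lambda(\m M/\x M)<\gamma_c\,\lambda(M/\m M)$, and
\item $\Ext^i_R(M,R)=0$ for all $i\gg0$.
\end{enumerate}
Then $R$ is Gorenstein.
\end{cor}

\begin{proof}
We may complete, so that $R$ has a canonical module $\omega$.  Condition
(2) passes to the finite length module $L=M/\x M$.  Since
\[
\RHom_R(L,R)\simeq\RHom_R(L\otimes^{\mathbf L}_R\omega,\omega),
\]
duality gives $\Tor^R_n(L,\omega)=0$ for $n\gg0$.  For such $n$, the module
$\Tor^R_n(L/\m L,\omega)$ embeds in $\Tor^R_{n-1}(\m L,\omega)$, so
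\[
\lambda(L/\m L)\,b_n(\omega)\le\lambda(\m L)\,b_{n-1}(\omega).
\]
By (1) and Theorem~A, the ring is Gorenstein.
\end{proof}

\section{Non-extremality and sharpness}

One might hope for a rate in Theorem~A that is independent of $c$.  For
spaces there is none.

\begin{eg}\label{eg:wedge}
Let $X=S^c\vee S^c$ with $c\ge2$.  Then $C_*(\Omega X)$ is quasi-isomorphic
to the free algebra $U$ on two generators of degree $c-1$.  Dualizing the
resolution $0\to U^2\to U\to k\to0$ gives
\[
\sum_n\mu_n(X)t^n=\frac{2-t^{c-1}}{1-2t^{c-1}}.
\]
So $\gamma_c$ cannot be replaced by any number larger than $2^{1/(c-1)}$.
The nonzero coefficients $2,3,6,12,\dots$ are the Bass numbers of the ring
$k[x,y]/(x,y)^2$.
\end{eg}

Jorgensen and Leuschke showed that the canonical module can grow much more
slowly than the residue field.  Their construction carries over to spaces.
It shows that the growth in Theorem~A is not simply that of the loop space
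homology.

\begin{eg}
Let $n\ge2$, let $Y$ be the connected sum of $g$ copies of $S^n\times S^n$,
and put $X=(S^n\vee S^n)\times Y$.  The generating series of the $\mu_i$ is
multiplicative on products, and equals $1$ for the closed manifold $Y$.
Thus $\mu_i(X)=\mu_i(S^n\vee S^n)$, which has growth rate $2^{1/(n-1)}$.
However, $Y$ retracts onto a wedge of $g$ copies of $S^n$, so
$H_*(\Omega X)$ has growth rate at least $g^{1/(n-1)}$.  The ratio of the
two rates tends to $0$ as $g\to\infty$.
\end{eg}

The tensor product is the only place where commutativity enters our
argument, and some such hypothesis is needed.

\begin{eg}
The noncommutative local algebra
$\Lambda=k\langle x,y\rangle/(x^2,y^2,yx)$ has basis $1,x,y,xy$.  Its left
socle is spanned by $x$ and $xy$, so it is not self-injective.  It is a
quadratic monomial algebra, and $\Ext^n_\Lambda(k,k)$ has a basis indexed
by the $n+1$ words $y^ix^{n-i}$.  Hence every finite dimensional
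$\Lambda$-module, including the injective hull of $k$, has Betti numbers of
at most linear growth.
\end{eg}

Example~\ref{eg:wedge} has no direct analogue among rings, since the Bass
numbers of a ring cannot have gaps.  We close with the problem this leaves
open.

\begin{question}
Is there a single $\gamma>1$ such that $b_n(\omega)\ge\gamma^n$ for $n\gg0$
over every non-Gorenstein Cohen--Macaulay local ring with canonical module
$\omega$?  Can one take $\gamma=2$?
\end{question}

\end{document}
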